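\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[Amenability, Transportation Cost and Contracting Groups]{Amenability, Transportation Cost and Contracting Self-Similar Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\big\lVert#1\big\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\Hom}{{\sf Hom}}
\newcommand{\Aut}{{\sf Aut}}
\newcommand{\Alt}{{\sf Alt}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

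\begin{document}

\begin{abstract}
We show that contracting self-similar groups need not be amenable. In particular, the universal Grigorchuk group is non-amenable, and there is a finite automaton generating a non-amenable torsion group. The proofs rest on a single criterion. To a suitable self-similar group generated by two finite subgroups we attach a finite electrical network. If the group is amenable and branches over a subgroup with no non-trivial homomorphisms to $\mathbb R$, then this network has conductance at most $1$. The constant $1$ is optimal. The criterion is obtained by applying the mean ergodic theorem to a Hilbert norm dominated by the transportation cost norm of the group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The class of contracting self-similar groups contains the first Grigorchuk group, the Gupta--Sidki groups and the iterated monodromy groups of expanding maps \cite{nek-book}. V. Nekrashevych \cite{nek-free} showed that none of its members has a non-abelian free subgroup, and it is a well-known problem whether all of them are amenable (see \cite{bkn,mnz,nek-free}). Amenability was proved for the Basilica group by L. Bartholdi and B. Vir\'ag \cite{bv}, for groups generated by bounded automata by Bartholdi, V. Kaimanovich and Nekrashevych \cite{bkn}, and for further classes in \cite{jns}. The strongest result known to us is due to N. Matte Bon, Nekrashevych and T. Zheng \cite{mnz}: a contracting group is amenable whenever its limit space has Ahlfors regular conformal dimension less than $2$. Here we answer the general question in the negative.

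Let $X$ be a finite alphabet and $X^*$ the rooted tree of words over $X$. The {\em section} of $g\in\Aut(X^*)$ at $v\in X^*$ is the automorphism $g|_v$ given by
$$
g(vw)=g(v)\,g|_v(w).
$$
A group $G\leqslant\Aut(X^*)$ is {\em self-similar} if it contains all sections of its elements. It is moreover {\em contracting} if there is one finite set that contains $g|_v$ for every $g\in G$ and all but finitely many $v$. The other terms used below are recalled in Section \ref{sec:networks}.

\begin{thm}\label{intro:branch}
For every even $D\geqslant 4$, there is a non-amenable finitely generated contracting group $G$ over an alphabet $X$ of $D(D+1)$ letters. It is self-replicating and regular branch, and it has a word length $\ell$ for which
$$
\ell(g|_x)\leqslant 1+\frac{\ell(g)}D
$$
for all $g\in G$ and $x\in X$.
\end{thm}

For such a group, $\log|X|/\log D$ is the usual upper bound on the conformal dimension given by the visual metrics on the limit space (see \cite{mnz}). This ratio tends to $2$ as $D\to\infty$, so the constant $2$ in the theorem of Matte Bon, Nekrashevych and Zheng cannot be increased.

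Our second result concerns a specific group. R. I. Grigorchuk \cite{grig84} constructed a family of groups $G_\omega$, indexed by sequences $\omega$ in three symbols, each with four marked generators. All of them are amenable. The {\em universal Grigorchuk group} $U$ is the four-generated group whose relations are those that hold in every $G_\omega$. It is a contracting group over six letters, generated by
$$
a=(14)(25)(36),\quad b=(a,a,1,b,b,b),\quad c=(a,1,a,c,c,c),\quad d=(1,a,a,d,d,d).
$$
Here $a$ permutes the letters and has trivial sections, while $b,c,d$ fix the letters and have the listed sections. The question of its amenability is due to Grigorchuk \cite{grig05}. A positive answer was announced in the preprint \cite{muchnik}, but the question is recorded as open in \cite{bgn}.

\begin{thm}\label{intro:universal}
The universal Grigorchuk group is not amenable. In fact, it has a non-amenable quotient that is a contracting self-similar $2$-group.
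\end{thm}

Non-amenable finitely generated torsion groups were known to exist among residually finite groups \cite{ershov} and among branch groups \cite{ks}. To our knowledge, none of the earlier examples is generated by a finite automaton, that is, by a finite set of tree automorphisms closed under taking sections.

\begin{cor}
There is a finite automaton that generates a non-amenable torsion group.
\end{cor}

Both theorems come from one criterion. We consider self-similar groups $G$ generated by two finite subgroups $A$ and $B$, and form the graph whose edges are the letters and whose vertices are the orbits of $A$ and of $B$ on $X$. In what we call a {\em network group} (Definition \ref{defi:network}), the generators have non-trivial sections only at certain leaves of this graph, and at each such leaf these sections make up either $A$ or $B$. The {\em conductance} is the effective conductance between the two kinds of leaves when every edge has unit resistance. For $K\leqslant G$, let $K^X$ be the group of automorphisms that fix every letter $x$ and have their section at $x$ in $K$.

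\begin{thm}\label{intro:criterion}
Let $G$ be a network group with a normal subgroup $K$ of finite index such that $K^X\leqslant G$ and $\Hom(K,\R)=\{0\}$. If $G$ is amenable, then its conductance is at most $1$.
\end{thm}

The bound cannot be lowered (Example \ref{exa:five}). The theorem may be read as a converse to the random walk method of \cite{bv,kaimanovich,bkn}, which derives amenability from the sections of a walk together moving more slowly than the walk itself. We do not decide the case of conductance exactly $1$.

One step of the proof resembles an argument of C. Rosendal \cite{rosendal}. He applies the mean ergodic theorem in the transportation cost space of a group, where the only invariant functionals are the homomorphisms to $\R$. For a finitely generated amenable group without such homomorphisms, this yields averages $\beta$ for which $\beta g$ can be transported to $\beta$ at arbitrarily small cost in the word metric. It follows that, for a vector $\phi$ in any unitary representation, $\beta(g\phi-\phi)$ is small compared with the {\em displacement} of $\phi$ under the generators. Reiter's condition would only make it small compared with the {\em norm} of $\phi$, which says nothing when $\phi$ is already nearly invariant.

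We apply Hilbert space averaging to the most nearly invariant vector $\phi$ supported in a large ball of $G$. Averaging over the group that fixes the subtree below a letter $x$ isolates the part of the displacement of $\phi$ that belongs to $x$, and in the limit these parts are orthogonal. Each of them gives rise to nearly invariant vectors supported in a smaller ball, which can do no better than $\phi$. When the conductance exceeds $1$, the parts add up to more than the whole.

Two known ideas enter. The passage to a limit of rescaled nearly invariant vectors goes back to N. Mok \cite{mok} and to N. Korevaar and R. Schoen \cite{korevaar}. The orthogonal splitting is the one behind Y. Shalom's theorem on the reduced cohomology of direct products \cite{shalom}. Self-similarity and Hilbert space geometry also meet in OpenAI's recent proof that Thompson's group $F$ is non-amenable (see \cite{kim}), but that argument is not used here.

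Sections \ref{sec:algebra} and \ref{sec:networks} contain the background on averages and on self-similar groups. The limiting Hilbert norm is constructed in Section \ref{sec:norms} and decomposed in Section \ref{sec:decomp}. Theorems \ref{intro:criterion} and \ref{intro:branch} are proved in Section \ref{sec:amenable}, and Theorem \ref{intro:universal} in Section \ref{sec:universal}.

\section{Group algebra, transportation cost and averages}\label{sec:algebra}

All groups are discrete. We identify the group algebra $\R G$ with the finitely supported real functions on $G$. Let $\M G$ and $\A G$ be the sets of elements whose coefficients sum to $0$ and to $1$ respectively, and let $\Delta G\subseteq \A G$ be the convex hull of $G$. For a finite subgroup $H$, put
$$
e_H=\frac1{|H|}\sum_{h\in H}h\in\Delta G.
$$
The algebra $\R G$ acts on $\ell^2(G)$ by $(g\phi)(h)=\phi(g\inv h)$, and $e_H$ acts as the orthogonal projection onto the $H$-invariant functions.

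Given a word length $\ell$ on $G$, the {\em transportation cost} or {\em Arens--Eells norm} on $\M G$ is
$$
\norm{\xi}_{\text{\rm\AE}}=\inf\Big\{\sum_i|t_i|\,\ell(h_i\inv g_i)\;\Big|\;\xi=\sum_it_i(g_i-h_i)\Big\}.
$$
By \cite[Theorem 1.1]{rosendal}, if $N\leqslant G$ is amenable and $\Hom(N,\R)=\{0\}$, then for every finite $E\subseteq N$,
$$
\inf_{\beta\in\Delta N}\;\max_{g\in E}\;\norm{\beta g-\beta}_{\text{\rm\AE}}=0.
$$

We need an analogue for Hilbert norms on $\M G$, where the limit of the averages can be identified on all vectors. So suppose that $\M G$ carries a positive semidefinite symmetric bilinear form invariant under left multiplication. Let $\HH$ be the Hilbert space obtained by dividing out the null vectors and completing. We use the same symbol for an element of $\M G$ and its image in $\HH$. The group $G$ acts orthogonally on $\HH$, and for $N\leqslant G$ we let $P_N$ be the orthogonal projection onto the $N$-invariant vectors.

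The two parts of the next lemma parallel the two steps of Rosendal's argument. In Hilbert space, the first is the theorem of L. Alaoglu and G. Birkhoff \cite{alaoglu} and does not require amenability.

\begin{lemma}\label{lem:average}
Let $N$ be a subgroup of $G$.
\begin{enumerate}
\item For every finite $E\subseteq\HH$ and $\eps>0$, there is $\beta\in\Delta N$ such that $\norm{\beta v-P_Nv}<\eps$ for all $v\in E$.
\item Suppose that $\Hom(N,\R)=\{0\}$ and that $\eta\in\R G$ sums to $0$ on every coset $Ng$. Then $P_N(\eta\xi)=0$ for all $\xi\in\R G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By passing to the diagonal action on $\HH^E$, it is enough to treat a single vector $v$ in an orthogonal representation. The closed convex hull of $Nv$ has a unique element of least norm, which is therefore $N$-invariant. As $P_N$ is constant on the hull, this element is $P_Nv$.

(2) Since $hh'-1=h(h'-1)+(h-1)$, the map $h\mapsto P_N(h-1)$ is a homomorphism from $N$ to $\HH$. Composing with linear functionals shows that it is zero. For $h\in N$ and $g\in G$, we thus have
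$$
P_N(hg-g)=P_N(h-1)+P_N\big(h(g-1)\big)-P_N(g-1)=0.
$$
Finally, $\eta$ is a linear combination of such elements $hg-g$, and hence so is $\eta\xi$.
\end{proof}

By (1), every bounded operator that commutes with $N$ also commutes with $P_N$.

\section{Self-similar groups and their networks}\label{sec:networks}

For $x\in X$ and $k\in\Aut(X^*)$, let $x*k$ be the automorphism that maps $xv$ to $xk(v)$ and fixes all words not beginning with $x$. Thus $K^X=\prod_{x\in X}x*K$. We have the rules
\begin{equation}\label{eq:rules}
(gh)|_x=g|_{h(x)}\,h|_x,\qquad g\,(x*k)\,g\inv=g(x)*\big(g|_x\,k\,(g|_x)\inv\big).
\end{equation}
If $G$ is self-similar and $G_x$ is the stabiliser of $x\in X$, then $\pi_x(g)=g|_x$ defines a homomorphism $\pi_x\colon G_x\to G$, which we extend linearly to $\R G_x$. Its kernel is denoted $N_x$. Observe that $gN_xg\inv=N_{g(x)}$ and that $N_x$ commutes with every $x*k$.

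The group $G$ is {\em self-replicating} if it is transitive on $X$ and $\pi_x$ is onto for some, equivalently every, letter $x$. It is then transitive on every level of the tree. A level-transitive self-similar group is {\em regular branch} if it has a subgroup $K$ of finite index with $K^X\leqslant K$.

Let now $A$ and $B$ be distinct non-trivial finite subgroups of $\Aut(X^*)$. Their {\em network} is the bipartite multigraph with one vertex for each $A$-orbit on $X$, one vertex for each $B$-orbit on $X$, and edge set $X$, where $x$ joins its $A$-orbit to its $B$-orbit. For $H\in\{A,B\}$, we say that an $H$-orbit $O$ is
\begin{itemize}
\item {\em plain} if $h|_x=1$ for all $h\in H$ and $x\in O$,
\item a {\em terminal of type $A$} if $O=\{x\}$ and $\{h|_x\mid h\in H\}=A$,
\item a {\em terminal of type $B$} if $O=\{x\}$ and $\{h|_x\mid h\in H\}=B$.
\end{itemize}
A {\em crossing} is a path without repeated vertices from a terminal of type $B$ to a terminal of type $A$.

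\begin{defi}\label{defi:network}
We call $G=\langle A,B\rangle$ a {\em network group} if every vertex is plain or a terminal, there is at least one crossing, and every crossing has at least two edges. The least number of edges in a crossing is the {\em width}. The {\em conductance} is
$$
\rho=\min\Big\{\sum_{x\in X}m_x^2\;\Big|\;m\in[0,\infty)^X\text{ and }\sum_{x\in\Gamma}m_x\geqslant1\text{ for every crossing }\Gamma\Big\}.
$$
\end{defi}

This is R. J. Duffin's formula for the effective conductance \cite{duffin}, but we only use it as a definition. By the Cauchy--Schwarz inequality, if there are $p$ edge-disjoint crossings with at most $l$ edges each, then
\begin{equation}\label{eq:parallel}
\rho\geqslant p/l.
\end{equation}

In a network group, $A\cup B$ is closed under taking sections, so $G$ is self-similar and generated by a finite automaton. We always let $\ell$ be the word length with respect to $A\cup B$.

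\begin{lemma}\label{lem:contract}
If $G$ is a network group of width $D$, then
$$
\ell(g|_x)\leqslant 1+\frac{\ell(g)-1}D
$$
for all $g\in G$ and $x\in X$. In particular, $G$ is contracting.
\end{lemma}

\begin{proof}
We may assume that $l=\ell(g)\geqslant 1$. Write $g=h_l\cdots h_1$ with $h_i\in H_i\in\{A,B\}$. Put $x_1=x$ and $x_{i+1}=h_i(x_i)$, and let $O_i$ be the $H_i$-orbit of $x_i$. The vertices $O_i$ and $O_{i+1}$ are equal or adjacent, since both are ends of the edge $x_{i+1}$. Now
$$
g|_x=h_l|_{x_l}\cdots h_1|_{x_1},
$$
where the $i$th factor is trivial if $O_i$ is plain and lies in the type of $O_i$ otherwise. If $O_i$ and $O_j$ are terminals of different types, then $|i-j|\geqslant D$. So the type changes at most $(l-1)/D$ times along the product, which gives the inequality. As $D\geqslant 2$, all sufficiently deep sections of $g$ lie in $A\cup B$.
\end{proof}

A crossing gives a way of transporting a lift of $e_B$ to a translate of a lift of $e_A$, one edge at a time.

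\begin{lemma}\label{lem:crossing}
Let $x=x_1,x_2,\ldots,x_l$ be the consecutive edges of a crossing of a network group $G$. Then there are $g_1,\ldots,g_l\in G$ and $\sigma,\tau\in\Delta G_x$ such that $g_i(x_i)=x$, $\pi_x(\sigma)=e_A$, $\pi_x(\tau)=e_B$ and
$$
\sigma g_l-\tau=\sum_{i=1}^l\pm\, g_i(e_A-e_B).
$$
In particular, $\pi_x$ is onto and $G$ is infinite.
\end{lemma}

\begin{proof}
Let $O_0,\ldots,O_l$ be the vertices of the crossing, where $O_i$ is an orbit of $H_i$. The groups $H_i$ alternate between $A$ and $B$. For $0<i<l$, the orbit $O_i$ contains the two letters $x_i$ and $x_{i+1}$ and is therefore plain. Choose $h_i\in H_i$ with $h_i(x_{i+1})=x_i$, and put $g_1=1$ and $g_{i+1}=g_ih_i$. Then $g_i(x_i)=x$ and $g_i|_{x_i}=1$ for all $i$.

Set $\tau=e_{H_0}$ and $\sigma=g_le_{H_l}g_l\inv$. A surjective homomorphism of finite groups maps the uniform measure to the uniform measure, so $\pi_x(\tau)=e_B$ and $\pi_x(\sigma)=\pi_{x_l}(e_{H_l})=e_A$. Because $g_{i+1}e_{H_i}=g_ie_{H_i}$, we also have
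$$
\sigma g_l-\tau=g_le_{H_l}-e_{H_0}=\sum_{i=1}^lg_i(e_{H_i}-e_{H_{i-1}}).
$$
Finally, the image of $\pi_x$ contains $A$ and $B$, while $G_x\neq G$ since $l\geqslant2$. So a proper subgroup of $G$ maps onto $G$, and $G$ is infinite.
\end{proof}

To verify that $K^X\leqslant G$ in examples, we use a standard fact about subgroups of direct products (cf. \cite{bridson}). Let $\gamma_1(M)=M,\gamma_2(M),\ldots$ denote the lower central series of $M$.

\begin{lemma}\label{lem:commutator}
Let $L\leqslant G_1\times\cdots\times G_n$ with $n\geqslant 2$ and let $M\leqslant G_1$. Suppose that, for all $g\in M$ and $j\neq1$, some element of $L$ has first coordinate $g$ and $j$th coordinate $1$. Then $L$ contains $\gamma_{n-1}(M)\times1\times\cdots\times1$.
\end{lemma}

\begin{proof}
Given $g_2,\ldots,g_n\in M$, choose $f_j\in L$ with first coordinate $g_j$ and $j$th coordinate $1$. The iterated commutator $[f_2,\ldots,f_n]$ equals $([g_2,\ldots,g_n],1,\ldots,1)$, and the elements $[g_2,\ldots,g_n]$ generate $\gamma_{n-1}(M)$.
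\end{proof}

\section{Hilbert norms from nearly invariant vectors}\label{sec:norms}

In this section and the next, $G=\langle A,B\rangle$ is an amenable network group and $K$ is a normal subgroup of finite index with $K^X\leqslant G$ and $\Hom(K,\R)=\{0\}$. We fix a finite set $C$ with $G=\bigsqcup_{c\in C}Kc$.

For $n\geqslant1$, let $\theta_n$ be the minimum of $\norm{\phi-e_B\phi}_2$ over all $A$-invariant unit vectors $\phi\in\ell^2(G)$ supported in the ball $\{\ell\leqslant n\}$, and let $\phi_n$ attain this minimum. As $G$ is infinite, $\theta_n>0$. Applying $e_A$ to indicator functions of F\o lner sets shows that $\theta_n\to0$. Since $e_B$ is an orthogonal projection, the definition of $\theta_n$ gives
\begin{equation}\label{eq:gap}
\norm{e_Af-e_Bf'}_2\geqslant\norm{e_Af-e_Be_Af}_2\geqslant\theta_n\norm{e_Af}_2
\end{equation}
whenever $f,f'\in\ell^2(G)$ and $f$ is supported in $\{\ell\leqslant n-1\}$.

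Every element of $A\cup B$ moves $\phi_n$ by at most $2\theta_n$. It follows that
\begin{equation}\label{eq:dominated}
\norm{\xi\phi_n}_2\leqslant2\theta_n\norm{\xi}_{\text{\rm\AE}}\qquad(\xi\in\M G).
\end{equation}
We may therefore fix a non-principal ultrafilter $\mathcal U$ on $\N$ and define a left-invariant positive semidefinite form on $\M G$ by
$$
\langle\xi,\zeta\rangle=\lim_{n\to\mathcal U}\frac{\langle\xi\phi_n,\zeta\phi_n\rangle_{\ell^2(G)}}{\theta_n^2}.
$$
From now on, $\HH$ is the associated Hilbert space and $\norm\cdot$ is its norm. By construction,
\begin{equation}\label{eq:unit}
\norm{e_A-e_B}=1.
\end{equation}
Also, applying \eqref{eq:dominated} to $\xi-1$ shows that
\begin{equation}\label{eq:mass}
\lim_n\norm{\xi\phi_n}_2=1\qquad(\xi\in\A G).
\end{equation}

The next lemma is where contraction and the minimality of $\phi_n$ are used. Maps defined on $G$ are extended linearly to $\R G$.

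\begin{lemma}\label{lem:minimal}
Let $x\in X$ and suppose that $F,F'\colon G\to\A G$ satisfy
$$
F(kg)=(x*k)F(g),\qquad F'(kg)=(x*k)F'(g)
$$
for all $k\in K$ and $g\in G$. Then
$$
\frac1{|C|}\sum_{c\in C}\Norm{F(ce_A)-F'(ce_B)}^2\geqslant1.
$$
\end{lemma}

\begin{proof}
For $h\in G$, write $s(h)=h|_{h\inv(x)}$. By \eqref{eq:rules}, we have $s((x*k)h)=k\,s(h)$ for $k\in K$. So, with $T=s\inv(C)$, every element of $G$ is uniquely of the form $(x*k\inv)h$ with $k\in K$ and $h\in T$. Moreover, by Lemma \ref{lem:contract},
\begin{equation}\label{eq:half}
\ell(k)\leqslant\tfrac12\,\ell\big((x*k\inv)h\big)+1+\max_{c\in C}\ell(c)\qquad(k\in K,\;h\in T).
\end{equation}

Fix $n$ and define, for $h\in T$, functions on $G$ by
$$
f_h(g)=\big(F(g\inv)\phi_n\big)(h),\qquad f'_h(g)=\big(F'(g\inv)\phi_n\big)(h).
$$
If $g\inv=kc$ with $k\in K$ and $c\in C$, then
$$
f_h(g)=\big(F(c)\phi_n\big)\big((x*k\inv)h\big),
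$$
and similarly for $f_h'$. There are only finitely many elements $F(c)$ and $F'(c)$, and each has finite support. So \eqref{eq:half} shows that $f_h$ and $f_h'$ are supported in $\{\ell\leqslant n/2+r\}$, where $r$ depends on neither $n$ nor $h$. For large $n$, inequality \eqref{eq:gap} thus applies to all pairs $f_h,f_h'$.

With $g\inv=kc$ as before, we have
\begin{align*}
(e_Af_h)(g)&=\big(F(g\inv e_A)\phi_n\big)(h)=\big(F(ce_A)\phi_n\big)\big((x*k\inv)h\big),\\
(e_Bf'_h)(g)&=\big(F'(g\inv e_B)\phi_n\big)(h)=\big(F'(ce_B)\phi_n\big)\big((x*k\inv)h\big).
\end{align*}
Squaring \eqref{eq:gap} and summing over $h\in T$ therefore gives
$$
\sum_{c\in C}\Norm{\big(F(ce_A)-F'(ce_B)\big)\phi_n}_2^2\;\geqslant\;\theta_n^2\sum_{c\in C}\Norm{F(ce_A)\phi_n}_2^2.
$$
Now divide by $\theta_n^2$, take the limit along $\mathcal U$ and use \eqref{eq:mass}.
\end{proof}

\section{Decompositions along the first level}\label{sec:decomp}

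The group $K^X$ is normal and of finite index in the wreath product $G^X\rtimes{\sf Sym}(X)$, and hence also in its subgroup $G$. It follows that $N_x\cap K^X=\prod_{y\neq x}y*K$ has finite index in $N_x$. A homomorphism to $\R$ that vanishes on a subgroup of finite index is zero, so
$$
\Hom(K^X,\R)=\{0\},\qquad\Hom(N_x,\R)=\{0\}.
$$
Both parts of Lemma \ref{lem:average} thus apply to these groups. Put
$$
P=P_{K^X},\qquad P_x=P_{N_x},\qquad Q_x=P_x(I-P).
$$
As $K^X$ is normal, $P$ commutes with $G$ and hence with each $P_x$. So $Q_x$ is an orthogonal projection, and
\begin{equation}\label{eq:permute}
gP_x=P_{g(x)}\,g,\qquad gQ_x=Q_{g(x)}\,g\qquad(g\in G).
\end{equation}

\begin{lemma}\label{lem:orthogonal}
The projections $Q_x$, $x\in X$, have pairwise orthogonal ranges.
\end{lemma}

\begin{proof}
Let $v$ be in the range of $Q_x$ and put $w=P_{x*K}v$. Since $N_x$ fixes $v$ and commutes with $x*K$, it also fixes $w$. Thus $w$ is $K^X$-invariant. But $Pv=0$, so $\norm w^2=\langle v,w\rangle=0$. This shows that $v$ is orthogonal to all $(x*K)$-invariant vectors. For $y\neq x$, we have $x*K\leqslant N_y$, so these vectors include the range of $Q_y$.
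\end{proof}

Equation \eqref{eq:unit} says that $e_A$ and $e_B$ are at distance $1$. We now show that their lifts to $G_x$ remain at least this far apart after projecting to the single summand $Q_x\HH$.

\begin{prop}\label{prop:summand}
Let $x\in X$ and suppose that $\sigma,\tau\in\Delta G_x$ satisfy $\pi_x(\sigma)=e_A$ and $\pi_x(\tau)=e_B$. Then, for all $\xi,\zeta\in\A G$,
$$
\Norm{Q_x(\sigma\xi-\tau\zeta)}\geqslant1.
$$
\end{prop}

\begin{proof}
We first prove the inequality with $P_x$ in place of $Q_x$. The assumptions imply that $\pi_x$ is onto. For $c\in C$, choose $\lambda(c)\in G_x$ with $\pi_x(\lambda(c))=c$, and set $\lambda(kc)=(x*k)\lambda(c)$ for $k\in K$. Then $\pi_x(\lambda(g))=g$ and $\lambda(kg)=(x*k)\lambda(g)$ for all $g\in G$ and $k\in K$.

Let $\beta\in\Delta N_x$. Because $\beta$ commutes with $x*K$, Lemma \ref{lem:minimal} applies to the maps $F(g)=\beta\lambda(g)\xi$ and $F'(g)=\beta\lambda(g)\zeta$. It gives
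$$
\frac1{|C|}\sum_{c\in C}\Norm{\beta\big(\lambda(ce_A)\xi-\lambda(ce_B)\zeta\big)}^2\geqslant1.
$$
As $\beta$ was arbitrary, Lemma \ref{lem:average}(1) yields
\begin{equation}\label{eq:projected}
\frac1{|C|}\sum_{c\in C}\Norm{P_x\big(\lambda(ce_A)\xi-\lambda(ce_B)\zeta\big)}^2\geqslant1.
\end{equation}
The elements $\lambda(ce_A)$ and $\lambda(c)\sigma$ of $\R G_x$ have the same image under $\pi_x$, so their difference sums to $0$ on every coset of $N_x$. The same holds for $\lambda(ce_B)$ and $\lambda(c)\tau$. By Lemma \ref{lem:average}(2) and \eqref{eq:permute}, it follows that
$$
P_x\big(\lambda(ce_A)\xi-\lambda(ce_B)\zeta\big)=P_x\lambda(c)(\sigma\xi-\tau\zeta)=\lambda(c)P_x(\sigma\xi-\tau\zeta).
$$
So all terms of \eqref{eq:projected} are equal, and $\norm{P_x(\sigma\xi-\tau\zeta)}\geqslant1$.

We may replace $\xi,\zeta$ by $\xi+u,\zeta+v$ for any $u,v\in\M G$. By density, we obtain
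\begin{equation}\label{eq:perturbed}
\Norm{P_x\big((\sigma\xi-\tau\zeta)+\sigma u-\tau v\big)}\geqslant1\qquad(u,v\in\HH).
\end{equation}
Let $\mu\in\Delta G$ be uniformly distributed on a transversal for $K^X$ in $G$. Both $\sigma\mu$ and $\tau\mu$ project to the uniform measure on $G/K^X$, so $P(\sigma\mu-\tau\mu)=0$ by Lemma \ref{lem:average}(2). For $u=P(\mu-\xi)$ and $v=P(\mu-\zeta)$, we therefore have
$$
\sigma u-\tau v=P(\sigma\mu-\tau\mu)-P(\sigma\xi-\tau\zeta)=-P(\sigma\xi-\tau\zeta).
$$
Inserting this in \eqref{eq:perturbed} proves the proposition.
\end{proof}

\section{Amenability of network groups}\label{sec:amenable}

We can now prove the criterion stated as Theorem \ref{intro:criterion}.

\begin{thm}\label{thm:criterion}
Let $G$ be a network group with a normal subgroup $K$ of finite index such that $K^X\leqslant G$ and $\Hom(K,\R)=\{0\}$. If $G$ is amenable, then $\rho\leqslant1$.
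\end{thm}

\begin{proof}
For $x\in X$, put $m_x=\norm{Q_x(e_A-e_B)}$. By Lemma \ref{lem:orthogonal} and \eqref{eq:unit},
$$
\sum_{x\in X}m_x^2\leqslant1.
$$
Let $x=x_1,\ldots,x_l$ be the edges of a crossing and take $g_i$, $\sigma$ and $\tau$ from Lemma \ref{lem:crossing}. By \eqref{eq:permute}, we have $Q_xg_i=g_iQ_{x_i}$. Proposition \ref{prop:summand}, with $\xi=g_l$ and $\zeta=1$, then gives
$$
1\leqslant\Norm{Q_x(\sigma g_l-\tau)}\leqslant\sum_{i=1}^l\Norm{Q_xg_i(e_A-e_B)}=\sum_{i=1}^lm_{x_i}.
$$
Thus $m$ is admissible in the definition of $\rho$, whence $\rho\leqslant1$.
\end{proof}

\begin{exa}[Five letters, and optimality of the bound]\label{exa:five}
Let $X=X_1\sqcup X_2$, where $|X_1|=s\geqslant1$, $|X_2|=t\geqslant2$ and $s+t\geqslant5$. Let $A=\Alt(X)$ act with trivial sections. For $u\in A^{X_2}$, let $b_u$ be the automorphism that fixes all letters and has sections
$$
b_u|_x=b_u\quad(x\in X_1),\qquad b_u|_x=u(x)\quad(x\in X_2).
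$$
The $b_u$ form a group $B\cong A^{X_2}$. The network is a star with $s$ terminals of type $B$ and $t$ of type $A$. So $G=\langle A,B\rangle$ is a network group of width $2$, and
$$
\rho=\min\{sp^2+tq^2\mid p+q=1\}=\frac{st}{s+t}.
$$

Let $L\leqslant G^X$ be the subgroup of $G$ fixing all letters. As $A$ is $2$-transitive, the projection of $L$ to an ordered pair of distinct coordinates is a subgroup of $G^2$ that does not depend on the pair. Two letters of $X_2$ show that it contains $A\times A$. One letter from each of $X_1$ and $X_2$ then shows that it contains $B\times1$ and $1\times B$, so it is all of $G^2$. The group $G$ is perfect, being generated by perfect groups. Hence $G^X\leqslant G$ by Lemma \ref{lem:commutator}, and Theorem \ref{thm:criterion} applies with $K=G$.

For $s=2$ and $t=3$, we get $\rho=6/5$ and thus a non-amenable contracting group $G\cong G^5\rtimes\Alt(5)$. For $s=1$, the generators are bounded automata, so $G$ is amenable by \cite{bkn}, while $\rho=t/(t+1)$ can be arbitrarily close to $1$.
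\end{exa}

\begin{proof}[Proof of Theorem \ref{intro:branch}]
Let $X=X_1\sqcup\cdots\sqcup X_D$ with $|X_i|=D+1$, and put $S_i=\Alt(X_i\cup X_{i+1})$ for $1\leqslant i<D$. Set
$$
A=S_1\times S_3\times\cdots\times S_{D-1},\qquad S=S_2\times S_4\times\cdots\times S_{D-2},
$$
and let $A$ act on $X^*$ with trivial sections. For $(s,u)\in S\times A$, let $b_{s,u}$ permute the letters by $s$ and have sections
$$
b_{s,u}|_x=\begin{cases}b_{s,u}&\text{if }x\in X_1,\\u&\text{if }x\in X_D,\\1&\text{otherwise.}\end{cases}
$$
Since $S$ fixes $X_1$ and $X_D$ pointwise, the $b_{s,u}$ form a group $B\cong S\times A$.

The plain vertices of the network are the sets $X_i\cup X_{i+1}$. The remaining vertices are the $B$-orbits of the letters in $X_1$, which are terminals of type $B$, and of the letters in $X_D$, which are terminals of type $A$. The crossings are exactly the sequences $x_1,\ldots,x_D$ with $x_i\in X_i$. So $G=\langle A,B\rangle$ is a network group of width $D$, and $\rho\geqslant(D+1)/D>1$ by \eqref{eq:parallel}. By Lemma \ref{lem:contract}, $G$ is contracting and satisfies the stated length estimate. It is transitive on $X$, and hence self-replicating by Lemma \ref{lem:crossing}.

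Let $K$ be the normal closure of $A$ in $G$. It has finite index, since $G/K$ is a quotient of $B$. It is generated by torsion elements, so $\Hom(K,\R)=\{0\}$. Fix $x\in X_D$ and distinct $y,z\in X_{D-1}$, and let $a\in S_{D-1}\leqslant A$ be the cycle $x\mapsto y\mapsto z\mapsto x$. By \eqref{eq:rules}, for every $u\in A$,
$$
b_{1,u}\,a\,b_{1,u}\inv\,a\inv=(x*u)(y*u\inv)\in K.
$$
Symmetrically, $(x*v)(z*v\inv)\in K$ for every $v\in A$. The commutator of these two elements is $x*[u,v]$. As $A$ is perfect, we get $x*A\leqslant K$. Conjugating by $G_x$, which $\pi_x$ maps onto $G$, gives $x*K\leqslant K$, and transitivity on $X$ then gives $K^X\leqslant K$. So $G$ is regular branch, and it is non-amenable by Theorem \ref{thm:criterion}.
\end{proof}

\section{The universal Grigorchuk group}\label{sec:universal}

Let $A=\{1,a\}$ and $B=(\Z/2\Z)^2$, and let $\Omega$ be the set of the three epimorphisms $B\to A$. For $\omega=\omega_1\omega_2\cdots\in\Omega^\N$, write $\omega'=\omega_2\omega_3\cdots$. Let $a$ act on $\{0,1\}^*$ by changing the first letter, and for $b\in B$ define recursively
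$$
b_\omega(0v)=0\,\omega_1(b)(v),\qquad b_\omega(1v)=1\,b_{\omega'}(v).
$$
Then $G_\omega=\langle a,b_\omega\mid b\in B\rangle$ is a quotient of the free product of $A$ and $B$, which we denote by $\Lambda$. For non-empty $\Sigma\subseteq\Omega^\N$, let $G_\Sigma$ be the image of $\Lambda$ in $\prod_{\omega\in\Sigma}G_\omega$. The universal group is $U=G_{\Omega^\N}$, and every $G_\Sigma$ is a quotient of it.

The group $U$ maps onto the infinite dihedral group, so it has subgroups of finite index with non-trivial homomorphisms to $\R$. We avoid these by passing to a torsion quotient. Call $\omega$ {\em $w$-homogeneous} if any $w$ consecutive terms include all three elements of $\Omega$. The next lemma is Grigorchuk's torsion argument \cite{grig84}. We repeat it because we need a bound that is uniform in $\omega$.

\begin{lemma}\label{lem:torsion}
If all sequences in $\Sigma$ are $w$-homogeneous, then $G_\Sigma$ is a $2$-group.
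\end{lemma}

\begin{proof}
Every $g\in \Lambda$ is conjugate either to an element of $A\cup B$ or to a word $ab_1\cdots ab_n$ with $n\geqslant 1$ and $b_i\in B\setminus\{1\}$. We say that $g$ has {\em complexity} $0$ or $n$ respectively. We show by induction on the complexity $n$ that the order of $g$ in $G_\omega$ divides $2^{wn+1}$ for every $w$-homogeneous $\omega$. This is clear for $n=0$, so let $g=ab_1\cdots ab_n$.

If $n$ is even, then $g$ fixes both letters, and its two sections in $G_{\omega'}$ are represented by
$$
b_1\,\omega_1(b_2)\cdots b_{n-1}\,\omega_1(b_n)\qquad\text{and}\qquad\omega_1(b_1)\,b_2\cdots\omega_1(b_{n-1})\,b_n.
$$
These words have complexity at most $n/2$, and the induction hypothesis applies.

If $n$ is odd, apply the same formula to $g^2$. Each of its sections is represented by a word in which $b_1,\ldots,b_n$, in some order, alternate with $\omega_1(b_1),\ldots,\omega_1(b_n)$, in some order. If some $\omega_1(b_i)$ is trivial, both words have complexity less than $n$. Otherwise, they are conjugate to words of the same form as $g$, with the same letters $b_i$, and we repeat the step with $\omega'$. Since $\omega_j(b_1)=1$ for some $j\leqslant w$, the complexity drops after at most $w$ squarings. So the order of $g$ divides $2^w\cdot2^{w(n-1)+1}$.
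\end{proof}

For a finite word $y$ over $\Omega$, put $\Sigma_y=\{\omega\mid y\omega\in\Sigma\}$. Let $J$ be the set of $i\in\Omega$ with $\Sigma_i\neq\emptyset$, and let $L=\langle B,aBa\rangle$ be the subgroup of index $2$ in $G_\Sigma$ that fixes the first binary letter. For $p=(e,i)\in\{0,1\}\times J$, taking sections at $e$ in the coordinates $\omega$ that begin with $i$ defines a homomorphism $\psi_p\colon L\to G_{\Sigma_i}$. Explicitly, for $b\in B$,
\begin{equation}\label{eq:psi}
\psi_{(0,i)}(b)=\psi_{(1,i)}(aba)=i(b),\qquad\psi_{(1,i)}(b)=\psi_{(0,i)}(aba)=b.
\end{equation}
In particular, each $\psi_p$ is onto.

\begin{lemma}\label{lem:index}
If all sequences in $\Sigma$ are $w$-homogeneous, then the image of $L$ under $(\psi_p)_p$ has finite index in $\prod_{(e,i)\in\{0,1\}\times J}G_{\Sigma_i}$.
\end{lemma}

\begin{proof}
Fix $p=(e,i)$. By Lemma \ref{lem:torsion}, $G_{\Sigma_i}$ is a torsion group. For $q=(f,j)\neq p$, consider its normal subgroup $M_q=\psi_p(\ker\psi_q)$. Let $d\in B$ be the non-trivial element of $\ker j$. By \eqref{eq:psi}, $\ker\psi_q$ contains $d$ if $f=0$ and contains $ada$ if $f=1$. If $e\neq f$, then $\psi_p$ maps this element to $d$. If $e=f$, then $i\neq j$ and $\psi_p$ maps it to $i(d)=a$. In both cases, $G_{\Sigma_i}/M_q$ is a torsion group generated by two elements of order at most $2$, and so it is finite.

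Thus $M=\bigcap_{q\neq p}M_q$ has finite index in $G_{\Sigma_i}$. So does $\gamma_5(M)$, because $M/\gamma_5(M)$ is a finitely generated nilpotent torsion group. There are at most six coordinates, so Lemma \ref{lem:commutator} shows that the image of $L$ contains the copy of $\gamma_5(M)$ in coordinate $p$. As $p$ was arbitrary, the lemma follows.
\end{proof}

\begin{thm}\label{thm:blocks}
Let $Y\subseteq\Omega^r$ be a non-empty set of words, each of which contains all three elements of $\Omega$, and let $\Sigma=Y^\N$ be the set of their infinite concatenations. Then $G_\Sigma$ is a $2$-group and is isomorphic to a network group. If $|Y|>2^r$, then $G_\Sigma$ is not amenable.
\end{thm}

\begin{proof}
All sequences in $\Sigma$, and all their shifts, are $2r$-homogeneous. So $G=G_\Sigma$ is a $2$-group by Lemma \ref{lem:torsion}.

Let $X=\{0,1\}^r\times Y$. We let $g\in G$ act on a word $(v_1,y_1)\cdots(v_n,y_n)$ by fixing the $y_i$ and acting on $v_1\cdots v_n$ as it does in $G_\omega$, where $\omega\in\Sigma$ is any sequence beginning with $y_1\cdots y_n$. The choice of $\omega$ does not matter, and we obtain a faithful action on $X^*$. All $A$-orbits on $X$ are plain and have two elements. For $y=i_1\cdots i_r\in Y$, an element $b\in B$ acts on the letters $(v,y)$ as follows.
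\begin{itemize}
\item It fixes $(1^r,y)$, with section $b$.
\item It fixes $(1^{r-1}0,y)$, with section $i_r(b)$.
\item For $j<r$, it maps $(1^{j-1}0u,y)$ to $(1^{j-1}0\,i_j(b)(u),y)$, with trivial section.
\end{itemize}
So the $2^r$ letters with second coordinate $y$ form a subgraph with one terminal of each type, in which all other vertices are plain and have degree $2$. The two terminals are the only vertices of odd degree in this subgraph and are therefore joined by a path. They are not adjacent, since both are $B$-orbits. Hence $G$ is a network group, and \eqref{eq:parallel} gives
$$
\rho\geqslant\frac{|Y|}{2^r}.
$$

Next, apply Lemma \ref{lem:index} to $\Sigma$, then to each non-empty $\Sigma_i$, and so on. By induction on $j\leqslant r$, taking sections maps the subgroup of $G$ that fixes the first $j$ binary letters onto a subgroup of finite index in $\prod_{(v,y)}G_{\Sigma_y}$. Here $v$ ranges over $\{0,1\}^j$ and $y$ over the prefixes of length $j$ of words in $Y$. For $y\in Y$, we have $\Sigma_y=\Sigma$. So the case $j=r$ says that $G\cap G^X$ has finite index in $G^X$.

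It follows that $\{g\in G\mid x*g\in G\text{ for all }x\in X\}$ has finite index in $G$. Its normal core $K$ then has finite index and satisfies $K^X\leqslant G$. As $K$ is a torsion group, $\Hom(K,\R)=\{0\}$. If $|Y|>2^r$, then $\rho>1$, and $G$ is non-amenable by Theorem \ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:universal} and its corollary]
There are $36>2^4$ words of length $4$ over $\Omega$ that contain all three symbols. Let $Y$ be the set of these. By Theorem \ref{thm:blocks} and Lemma \ref{lem:contract}, $G_{Y^\N}$ is a non-amenable contracting $2$-group generated by a finite automaton. It is a quotient of $U$, so $U$ is not amenable either.
\end{proof}

Theorem \ref{thm:criterion} gives no information at the critical value, which is attained in Theorem \ref{thm:blocks} when $|Y|=2^r$.

\begin{prob}
Is every network group of conductance exactly $1$ amenable?
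\end{prob}

\end{document}
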